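\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{freiheit}{Theorem}
\newtheorem*{intromain}{Theorem~\ref{main}}
\newtheorem*{introcor}{Corollary~\ref{iterated}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\normal}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\bs}{BS}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\tor}{Tor}

\begin{document}

\title{Hyperbolic one-relator products}
\author{Claude}
\date{Autonomous unpublished manuscript}

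\begin{abstract}
We prove that a one-relator product of two locally indicable groups is hyperbolic exactly when both factors are hyperbolic and it has no Baumslag--Solitar subgroups, and that the factors are then quasi-convex. For free factors this is Gersten's conjecture. Our factors may have any dimension, and nothing further is assumed about their subgroups. For the proof, we present the product as a quotient of a simpler one, study a limit measure on the corridors of large diagrams, and classify the invariant currents of automorphisms of free products.
\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic group cannot contain a Baumslag--Solitar group $\bs(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle$, where $mn\neq0$, and it is natural to ask in which classes of groups this is the only obstruction. Gersten conjectured that one-relator groups form such a class. Linton \cite{Lin} reduced the conjecture to two explicit families, the primitive extension groups: if all subgroups of a one-relator group that lie in these families are hyperbolic (and virtually special), then so is the group. Along the way he obtained quasi-convexity of Magnus subgroups in the hyperbolic case. The conjecture has since been proved in \cite{OA}, with virtual specialness following in \cite{OAs}. Kharlampovich and Miasnikov \cite{KM} went on to determine the relatively hyperbolic structures on all torsion-free one-relator groups.

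These results concern one relation imposed on a free group. In this article we replace the free group by a free product. A \emph{one-relator product} of groups $A$ and $B$ is a quotient $(A*B)/\normal{w}$, where $w$ is cyclically reduced of length at least two. A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. This is the usual hypothesis on the factors, because of the following result of Brodski\u{\i} and Howie \cite{Bro,H81}.

\begin{freiheit}[Freiheitssatz]
Locally indicable groups embed in their one-relator products.
\end{freiheit}

Our main result settles the question of hyperbolicity in this generality.

\begin{intromain}
A one-relator product $G$ of locally indicable groups $A$ and $B$ is hyperbolic if and only if $A$ and $B$ are hyperbolic and $G$ has no Baumslag--Solitar subgroups. In that case $A$ and $B$ are quasi-convex in $G$.
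\end{intromain}

With $A$ and $B$ free we recover Gersten's conjecture and the quasi-convexity of Magnus subgroups, neither of which is used in the proof. The factors can be far from free. Subgroups of right-angled Artin groups are locally indicable, so fundamental groups of closed hyperbolic manifolds of every dimension occur \cite{BHW}. Thus $G$ may have any cohomological dimension, and it need not be coherent. The theorem can also be iterated.

\begin{introcor}
Let $G_0$ be a locally indicable hyperbolic group. For $1\leq i\leq n$, let $G_i$ be a one-relator product of $G_{i-1}$ with a locally indicable hyperbolic group, whose relator is not a proper power. If $G_n$ has no Baumslag--Solitar subgroups, then it is hyperbolic and every $G_i$ is quasi-convex in it.
\end{introcor}

The proofs for free factors climb a Magnus hierarchy in which each vertex group is already known to be hyperbolic. This is not possible here. To shorten the relator one must pass to the subgroups of $A$ and $B$ generated by its syllables, and then to kernels of maps to $\Z$. These subgroups may be distorted, infinitely presented or infinitely generated. We therefore keep the factors whole and induct over groups that map \emph{onto} $G$. Labelling the syllable changes of $w$ by their heights defines a simpler one-relator product $\Gamma$ and an epimorphism $\Gamma\to G$. We show that $\Gamma$ has no Baumslag--Solitar subgroups, so that it is hyperbolic by induction. A failure of the theorem for $G$ then produces a limit measure on the corridors of large diagrams. This measure need not vanish, but it is carried by finitely many annuli. After attaching these annuli to $\Gamma$ we can fill the diagrams more cheaply, which is a contradiction.

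Several ingredients are borrowed. The plan of taking a limit measure, bounding the ranks of path stabilisers and ruling out the rays in an inverse limit of finite graphs is that of \cite{OA}, as presented and adapted in \cite{KMc,KM}. Our rank bound uses the $L^2$-independence argument of Antol\'{\i}n and Jaikin-Zapirain \cite{AJ}. The polygon and cut system arguments of Section \ref{prelim} are in the style of Ol'shanskii \cite{Ols}. The train track argument of Section \ref{autos} descends from \cite{BH,BFH,Bri}; see \cite{DL} for free products.

We do not extend the virtual specialness statement of \cite{Lin,OAs}. Whether a hyperbolic one-relator product of virtually special, locally indicable groups is virtually special is left open.

\section{Preliminaries on hyperbolic groups}
\label{prelim}

The trivial group counts as cyclic. We use the following facts about a torsion-free hyperbolic group without comment. A subgroup with no non-abelian free subgroup is cyclic, and so is the commensurator of an infinite cyclic subgroup. If $J$ and $J'$ are quasi-convex, then the limit set of $J\cap J'$ is the intersection of their limit sets, and $J\cap gJ'g^{-1}\neq1$ for only finitely many double cosets $JgJ'$ \cite{GMRS}.

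\subsection{Polygons}

\begin{lemma}
\label{bands}
For each $\delta$ there is $\kappa$ with the following property. A geodesic $n$-gon in a $\delta$-hyperbolic graph has a family of at most $2n$ \emph{bands}, that is, pairs of subsegments of sides that $\kappa$-fellow travel in opposite directions, such that the subsegments do not overlap, no two bands are linked, and all but $\kappa n$ of the perimeter is covered.
\end{lemma}

\begin{proof}
Consider any cyclic sequence of geodesics $\sigma_j=[a_j,b_j]$. Fix a base point $o$ and take Gromov products $m_j=(a_j\cdot b_j)_o$ and $p_j=(b_j\cdot a_{j+1})_o$. We show by induction that bands cover a length of at least $2\sum(p_j-m_j)-\kappa n$. This suffices, since $2\sum(p_j-m_j)$ is the perimeter when $b_j=a_{j+1}$ for all $j$. For $n=1$ the sum is zero.

Each $\sigma_j$ follows $[a_j,o]$ down to height $m_j$ and then follows $[o,b_j]$ up. Choose $i$ with $m=m_i$ maximal. If $p_{i-1}>m$, pair the adjacent parts of $\sigma_{i-1}$ and $\sigma_i$ between the heights $m$ and $p_{i-1}$, and truncate $\sigma_{i-1}$ at height $m$. Do the same at the other end of $\sigma_i$, and delete $\sigma_i$. The remaining $m_j$ change by $O(\delta)$, and the Gromov product across the new gap is at least $\min\{p_{i-1},m,p_i\}-O(\delta)$. So the sum drops by at most $(p_{i-1}-m)^++(p_i-m)^++O(\delta)$, which is half the length just covered, up to $O(\delta)$.
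\end{proof}

\subsection{Quotients}

Let $\pi\colon\Gamma\to G$ be an epimorphism from a hyperbolic group to a finitely presented group, and let $\mathcal R$ be a finite set of normal generators of its kernel. The \emph{cost over $\Gamma$} of $g\in\ker\pi$ is the least number of conjugates of elements of $\mathcal R^{\pm1}$ whose product is $g$. Changing $\mathcal R$ changes costs by a bounded factor.

\begin{lemma}
\label{area}
Let $A<\Gamma$ be a quasi-convex subgroup on which $\pi$ is injective. There is a constant $C$ such that, if $u$ is a word of length $n\geq1$ and $a$ is a geodesic word of $A$ with $\pi(u)=\pi(a)$, then
\[
|a|+\area_G(ua^{-1})\leq C\big(n+\cost(ua^{-1})\big).
\]
\end{lemma}

\begin{proof}
By quasi-convexity we may replace $a$ by a geodesic word of $\Gamma$. Let $k$ be the cost. Take a disc with $k$ holes, with outer boundary labelled $ua^{-1}$ and holes labelled by elements of $\mathcal R^{\pm1}$. A \emph{cut system} is a labelled graph in this surface whose complement is an open disc with boundary label trivial in $\Gamma$. Cut systems exist; choose one of least length. Collapsing the boundary circles turns it into a tree, so it consists of at most $2k$ arcs, and each has a geodesic label. Cutting along it gives a geodesic polygon with $O(k+n)$ sides, each of which is a single edge, a copy of an arc or a subword of $a$. By Lemma \ref{bands} and the isoperimetric inequality of $\Gamma$, it suffices to bound the length of a band.

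Suppose that one side of a long band lies on an arc $\beta$. Let $x$ be a vertex in the middle half of this side, and add a chord of length at most $\kappa$ from $x$ to a vertex $x'$ on the other side. This creates a cycle in the tree. Unless $x'$ lies on $\beta$ within $\kappa$ of $x$, the cycle contains a longer subpath of $\beta$, and deleting that subpath gives a shorter cut system. So the band joins the two copies of $\beta$ at nearly equal positions. Write the label of the polygon as $\beta U\beta^{-1}V$. For each suffix $\beta'$ of $\beta$ starting at such an $x$, the element $\beta'U\beta'^{-1}$ has length at most $2\kappa$. If the band is long enough, two of these elements coincide. We may then delete the part of $\beta$ between the two vertices, again contradicting minimality.

Suppose that both sides lie on $a$. The subword of $a$ between two corresponding vertices is equal in $G$ to a word of length at most $\kappa$. As $A$ is quasi-convex and embeds in $G$, such subwords have bounded length. The two sides run in opposite directions, so the band has bounded length.
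\end{proof}

\begin{lemma}
\label{attach}
Suppose that $\Gamma$ and $G$ are torsion-free and that infinite cyclic subgroups of $G$ have locally cyclic commensurators. Let $(u_i,u_i')$ be finitely many pairs in $\Gamma$ with $\pi(u_i)=\pi(u_i')\neq1$. Then $\pi$ extends to a hyperbolic group $\Gamma^*$, containing $\Gamma$ as a quasi-convex subgroup, over which the elements $u_i^N(u_i')^{-N}$, for $N\in\Z$, have bounded cost.
\end{lemma}

\begin{proof}
Let $C_1,\dots,C_r$ represent the conjugacy classes of maximal cyclic subgroups of $\Gamma$ containing the given elements. Choose them so that $\pi(C_j)$ and $\pi(C_l)$ are commensurable whenever they have commensurable conjugates. For each $i$ write $u_i=gxg^{-1}$ and $u'_i=g'x'g'^{-1}$ with $x\in C_j$ and $x'\in C_l$. Then $d_i=\pi(g'^{-1}g)$ commensurates $\pi(C_j)$, and so $\pi(x)=\pi(x')$. For each commensurability class, let $Z<G$ be the cyclic group generated by the corresponding $\pi(C_j)$ and $d_i$.

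Form a graph of groups with vertex groups $\Gamma$ and the groups $Z$, and with edge groups $C_j$. The $C_j$ form a malnormal family in $\Gamma$, so this splitting is acylindrical. Hence its fundamental group $\Gamma^*$ is hyperbolic and $\Gamma$ is quasi-convex in it \cite{BF,Kap}. Extend $\pi$ by the inclusions $Z<G$, sending the stable letters $\theta_j$ to $1$. The element $y=g'\theta_l^{-1}d_i\theta_jg^{-1}$ lies in the kernel and conjugates $u_i$ to $u_i'$. So $u_i^N(u_i')^{-N}=(u_i^Nyu_i^{-N})y^{-1}$ has cost at most $2\cost(y)$.
\end{proof}

\section{Automorphisms of free products}
\label{autos}

Let $K$ be a countable torsion-free group acting cocompactly on a tree $Y$ with trivial edge stabilisers, and let $S$ be the set of vertices with non-trivial stabiliser. Give $\partial K=S\sqcup\partial Y$ the topology generated by the two sides of each edge. This compact space depends only on the subgroups $K_s$, for $s\in S$. A \emph{current} is a $K$-invariant measure on pairs of distinct points of $\partial K$ which is finite on the pairs separated by any given edge.

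Let $P=K\rtimes\Z$ permute the subgroups $K_s$, so that it acts on $\partial K$, and let $\phi\colon P\to\Z$ be the projection. Two distinct points of $S$ form a \emph{periodic pair} if some element of $P-K$ fixes both.

\begin{proposition}
\label{currents}
Suppose that $P$ does not contain $\Z^2$. Then:
\begin{enumerate}
\item there are finitely many $K$-orbits of periodic pairs,
\item every $P$-invariant current is concentrated on periodic pairs.
\end{enumerate}
\end{proposition}

\begin{proof}
We induct on the Kurosh rank of $K$. There is nothing to prove if $K$ fixes a vertex. Otherwise, choose a maximal proper $P$-invariant free factor system carrying the $K_s$. The train track theorem for free products \cite{FM} provides the following:
\begin{itemize}
\item a cocompact metric $K$-tree $Y'$ with trivial edge stabilisers, whose non-trivial vertex stabilisers $K_u$ are the members of the system,
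\item a number $\lambda\geq1$ and maps $f_g\colon Y'\to Y'$, for $\phi(g)\geq0$, which extend the action of $K$, satisfy $f_gf_h=f_{gh}$, take vertices to vertices, and embed each edge with stretch factor $\lambda^{\phi(g)}$.
\end{itemize}
The $f_g$ are quasi-isometries, and they are isometries if $\lambda=1$. The proposition holds for each $K_u$ and its normaliser, by induction.

A turn is \emph{illegal} if some $f_g$ folds it. Two directions in the same $K$-orbit are never folded, so each direction makes an illegal turn with only finitely many others. Let $C$ bound the cancellation between the images of two consecutive parts of a geodesic when $\phi(g)=1$.

\smallskip
(1) A \emph{Nielsen path} will mean an edge if $\lambda=1$. If $\lambda>1$, it will mean a geodesic with exactly one illegal turn whose endpoints are fixed by some $f_g$ with $\phi(g)>0$. The geodesic between two fixed points of such an $f_g$ is a concatenation of Nielsen paths fixed by $f_g$. Indeed, when $\lambda>1$ each of its maximal legal segments is mapped over itself.

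There are finitely many $K$-orbits of Nielsen paths. This is clear if $\lambda=1$, so let $\lambda>1$. The two legs of a Nielsen path have equal length, at most $C/(\lambda-1)$. Interior points $y,y'$ of the legs at equal distance from the turn are identified by some $f_g$, and so are the outgoing directions at them. At most one of $y,y'$ has infinite valence, since $f_g$ is injective on such vertices. So, given the path up to $y$ and $y'$, there are finitely many choices for the outgoing directions. Hence the smallest edge paths containing Nielsen paths fall into finitely many orbits. Each contains just one Nielsen path, since if two were nested, the endpoints of the shorter would be identified by some $f_g$.

An element of $K$ fixing two points is trivial. So two elements fixing the same Nielsen path have a common power. Moreover, if $g$ fixes both $\rho$ and $h\rho$, where $h\in K$, then $h$ commutes with $g$ and so $h=1$. Thus the powers of a given $g$ fix only finitely many Nielsen paths. The same argument, with the inductive hypothesis, shows that they fix only finitely many points of $S$ in each $\partial K_u$.

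The periodic pairs lying in a single $\partial K_u$ form finitely many orbits, by induction. An element fixing any other periodic pair fixes a Nielsen path, so there are finitely many such elements up to conjugacy and common powers. By the previous paragraph, each accounts for finitely many pairs.

\smallskip
(2) Think of pairs as oriented geodesics in $Y$. Geodesics with a marked edge, taken modulo $K$, form a space of finite measure, and moving the mark preserves the measure. It follows that the $P$-orbit of an atom contains only finitely many $K$-orbits, so a pair in $S$ of positive measure is periodic. By Poincar\'e recurrence, the rays have measure zero, and almost every line with one end in some $\partial K_u$ has both ends there. By induction, it therefore suffices to show that a $P$-invariant current concentrated on lines of $Y'$ is zero. Note that it is finite on the lines crossing an edge of $Y'$, as there is an equivariant Lipschitz map $Y\to Y'$.

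Cut each line $\ell$ into segments $\sigma_i$, for $i\in\Z$: its edges if $\lambda=1$, and its maximal legal segments if $\lambda>1$. In the second case, a legal segment longer than $2C/(\lambda-1)$ has a subsegment that is never cancelled and grows exponentially. The total length of the current is invariant, so almost every line has no such segment.

We claim that for almost every $\ell$ and every $g$ with $\phi(g)\geq 0$, the segments $\sigma_i^g$ of $g\ell$ can be indexed so that $\sigma_i^g\subset f_g(\sigma_i)$. Indeed, $g\ell$ is a concatenation of parts of the $f_g(\sigma_i)$, and each of its segments uses at least one part. The measure of lines with a marked segment is finite and invariant, so almost surely no part vanishes and no two parts merge. It follows that $\sigma_i^g$ is determined by $g$, $\sigma_{i-1}$, $\sigma_i$ and $\sigma_{i+1}$.

There are countably many orbits of finite strings of segments. By recurrence along $\ell$, there are $i>0$ and $1\neq h\in K$ with $h\sigma_j=\sigma_{i+j}$ for $|j|\leq1$. By recurrence for $P/K$, there is $g$ with $\phi(g)>0$ and $\sigma_j^g=\sigma_j$ for $0\leq j\leq i$. Then
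\[
ghg^{-1}\sigma_0=ghg^{-1}\sigma_0^g=\sigma_i^g=\sigma_i=h\sigma_0.
\]
So $g$ and $h$ commute and generate $\Z^2$, a contradiction.
\end{proof}

\section{One-relator extensions}
\label{extensions}

The induction is best phrased in terms of complexes.

\begin{definition}
A \emph{one-relator extension} is a connected complex $Q=Q_0\cup\tau\cup_w D^2$ of the following kind. The complex $Q_0$ is two-dimensional, and the fundamental groups of its components, called the \emph{factors}, are locally indicable. The cell $\tau$ is an edge. The loop $w$ is not a proper power in $\pi_1(Q_0\cup\tau)$, and it crosses $\tau$ a positive number of times, which is minimal in its free homotopy class. This number is the \emph{complexity} of $Q$.
\end{definition}

Put $G=\pi_1(Q)$. Let $\Delta$ be obtained from the universal cover $\tilde Q$ by collapsing each component of the preimage of $Q_0$ to a vertex. Then $\Delta$ is simply connected, and $G$ acts freely and transitively on its edges and on its $2$-cells. The next theorem is due to Brodski\u{\i} and Howie \cite{Bro,H81,H82}. Its last part is the statement that no proper subword of the relator is trivial in $G$.

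\begin{theorem}
\label{howie}
The factors embed in $G$, the group $G$ is locally indicable, and the boundary of a $2$-cell of $\Delta$ crosses no edge twice.
\end{theorem}

Since $\Z G$ has no zero divisors, the chain complex of $\Delta$ is an exact sequence
\begin{equation}
\label{chain}
0\to\Z G\xrightarrow{\ p\ }\Z G\to\Z[\Delta^{(0)}]\to\Z\to0.
\end{equation}

\subsection{A rank inequality}

If $J$ is locally indicable, then $\Q J$ embeds in a division ring $\D_J$, its Linnell ring. For $J'<J$ we have $\D_{J'}\subset\D_J$, and the map $\D_{J'}\otimes_{\Q J'}\Q J\to\D_J$ is injective \cite{JL,Gra}. For a $J$-set $S$, regard the augmentation $\Q[S]\to\Q$ as a complex in degrees $1$ and $0$. Let $b(J,S)$ be the dimension of its first hyperhomology group with coefficients in $\D_J$. Thus $b(J,\emptyset)$ is the first $L^2$-Betti number of $J$.

\begin{lemma}
\label{inertia}
Let $\Sigma$ be a non-empty $J$-set such that $I=\ker(\Q[\Sigma]\to\Q)$ is isomorphic to $\Q J/\Q Jp$ for some $p\in\Q J$. Let $J'<J$, and let $S\to\Sigma$ be a map of $J'$-sets with fibres $S_x$. Then
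\[
\sum_{x\in J'\backslash\Sigma}b(J'_x,S_x)\leq b(J',S).
\]
\end{lemma}

\begin{proof}
Either $p=0$, or $p$ acts injectively on $\D_{J'}\otimes_{\Q J'}\Q J$. In both cases $\tor_1^{\Q J'}(\D_{J'},I)=0$. So the map from the complex $\Q[S]\to\Q[\Sigma]$ to the complex $\Q[S]\to\Q$ is injective on first hyperhomology. The former is the sum of the complexes induced from the $\Q[S_x]\to\Q$, and Shapiro's lemma applies.
\end{proof}

The first assertion below is due to Brodski\u{\i} \cite{Bro}.

\begin{lemma}
\label{commensurator}
Suppose that the factors are hyperbolic. Then two distinct vertices of $\Delta$ have cyclic common stabiliser. If $G$ has no Baumslag--Solitar subgroups, then its infinite cyclic subgroups have locally cyclic commensurators.
\end{lemma}

\begin{proof}
By Lemma \ref{inertia} with $\Sigma=\Delta^{(0)}$ and $S=\emptyset$, a free group of rank two fixes at most one vertex. This proves the first assertion.

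For the second, it suffices to show that $J=\langle c,h\rangle$ is cyclic whenever $h$ commensurates $\langle c\rangle\neq1$. Each vertex stabiliser $J_s$ is cyclic. This is clear if it contains a power of $c$. If not, each finitely generated subgroup of the kernel of the modular homomorphism $J_s\to\Q^\times$ centralises some $c^k\neq1$. Such a subgroup fixes $s$ and $c^ks$, and so is cyclic. Hence $J_s$ has no non-abelian free subgroup, as required.

By \eqref{chain}, $J$ has cohomological dimension at most two. Kropholler's theorem \cite{Kro} says that a finitely generated group of this kind with a commensurated infinite cyclic subgroup is a finite graph of infinite cyclic groups. Such a group is cyclic or has a Baumslag--Solitar subgroup.
\end{proof}

\subsection{A tree and a simpler extension}
\label{setup}

We shall prove the following by induction on complexity.

\begin{theorem}
\label{extension}
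Let $Q$ be a finite one-relator extension with hyperbolic factors. If $G=\pi_1(Q)$ has no Baumslag--Solitar subgroups, then $G$ is hyperbolic and the factors are quasi-convex.
\end{theorem}

In complexity one, $G$ is equal to its only factor. \emph{Until the end of Section \ref{corridors}, we fix $Q$ as in the theorem, of complexity at least two, and assume the theorem in lower complexity.}

Attach a circle to $Q_0$ at each end of $\tau$. This takes free products with free groups, so it changes neither the hypothesis nor the conclusion. Identify the edges of $\Delta$ with $G$, and let $E\ni1$ be the set of edges of a $2$-cell. The two circles give elements $z_0,z_1$ fixing the endpoints of the edge $1$. Put
\[
H=\langle E\rangle*\langle z_0\rangle*\langle z_1\rangle<G,
\]
and choose an epimorphism $\phi\colon H\to\Z$ killing $z_0$ and $z_1$.

The $H$-translates of our $2$-cell form a connected subcomplex $\Delta_H$ with edge set $H$. Each of its vertices has non-trivial stabiliser in $\ker\phi$. Distinct translates of $\Delta_H$ meet only in vertices. As $\Delta$ is simply connected, so is $\Delta_H$, and the incidence graph between the vertices of $\Delta$ and the translates of $\Delta_H$ is a tree.

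Call $\phi(g)$ the \emph{height} of the edge $g\in H$, and let $m=\max\phi(E)-\min\phi(E)\geq1$. Let $\Delta_{[a,b]}\subset\Delta_H$ consist of all vertices, the edges with height in $[a,b]$ and the $2$-cells that they span. Consider the graph of spaces
\[
\mathcal X=\bigcup_{i\in\Z}\big(\Delta_{[i,i+m]}\times\{i\}\big)\cup\big(\Delta_{[i+1,i+m]}\times[i,i+1]\big)\subset\Delta_H\times\R.
\]
We call the second coordinate the \emph{level}. Denote the underlying graph by $T$, the vertex spaces by $X_v$ and the edge spaces by $Y_e$. The group $H$ acts, shifting levels by $\phi$.

The projection $\mathcal X\to\Delta_H$ has contractible fibres, so $\mathcal X$ is simply connected and $T$ is a tree. A non-zero multiple of $p$ involves two heights differing by at least $m$, so each $Y_e$ is a tree. Hence each $X_v$ is simply connected. The pairs $(e,\epsilon)$, with $\epsilon$ an edge of $Y_e$, form $m$ free $H$-orbits. For each vertex $s$ of $\Delta_H$, the set $\{s\}\times\R$ projects to a line $L_s\subset T$.

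Now let $Q'$ be obtained from $Q$ by replacing $\tau$ with parallel edges $\tau_0,\dots,\tau_m$, where the relator crosses $\tau_j$ whenever the corresponding edge of $E$ has height $\min\phi(E)+j$. Put $\Gamma=\pi_1(Q')$. Identifying the $\tau_j$ gives an epimorphism $\pi\colon\Gamma\to G$. The complex $Q'$ is a one-relator extension of lower complexity in two ways, with distinguished edge $\tau_0$ or $\tau_m$. The respective factors $M^+$ and $M^-$ are free products of the factors of $Q$ with a free group.

Let $\Delta'$ be obtained from $\tilde Q'$ by collapsing the components over $Q_0$. If $v$ has level $i$, label each edge of $X_v$ of height $i+j$ by $\tau_j$. With these labels, $X_v$ lifts to an embedded subcomplex of $\Delta'$. Call the $\Gamma$-translates of these lifts \emph{pieces}, omitting those that are points. Each edge and each $2$-cell of $\Delta'$ lies in exactly one piece. So the incidence graph $T'$ between vertices and pieces is a tree. The map $\pi$ identifies the stabiliser of the lift of $X_v$ with $H_v$.

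\begin{proposition}
\label{gamma}
The group $\Gamma$ is hyperbolic, and $M^+$ and $M^-$ are quasi-convex in it.
\end{proposition}

\begin{proof}
By induction, we need only show that $\Gamma$ has no Baumslag--Solitar subgroups. The kernel of $\pi$ acts freely on $T'$. Let $\mathcal I$ be the quotient graph.

No $c\in G-1$ fixes an embedded cycle of $\mathcal I$. Indeed, the pieces in such a cycle come from a single translate of $\Delta_H$, so we may write it as $s_1,v_1,\dots,s_k,v_k$ with $v_i\in L_{s_i}\cap L_{s_{i+1}}$. No two of the lines $L_{s_i}$ share an edge $e$, since $c$ would then fix two vertices, and so an edge, of the tree $Y_e$. So the $v_i$ lie on a closed path in $T$ with no repeated edge, which is absurd.

Let $c\in\Gamma-1$ be elliptic on $T'$. The points fixed by some non-zero power of $c$ form a subtree, and by the previous paragraph this subtree embeds in $\mathcal I$. The commensurator of $\langle c\rangle$ preserves the subtree, and so embeds in $G$. If $\Gamma$ had a Baumslag--Solitar subgroup, it would contain $\Z^2$ or $\bs(k,l)$ with $|k|\neq|l|$. Each of these commensurates an infinite cyclic elliptic subgroup, and so would embed in $G$.
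\end{proof}

\subsection{Forks and directed paths}

For a vertex $s$ of $\Delta$, let $C_s$ be the $1$-skeleton of its preimage in $\tilde Q$. For a subcomplex $Y\subset\Delta$, let $\hat Y$ be the $1$-skeleton of its preimage. Each $\hat X_v$ lifts into a copy $W_v$ of the $1$-skeleton of $\tilde Q'$, which is a locally finite hyperbolic graph.

An edge at $v$ is \emph{upper} or \emph{lower} according to the level of its other endpoint. A \emph{fork} is a pair of distinct edges at a vertex, both upper or both lower. A path is \emph{directed} if the level increases along it.

For an edge $e$ at $v$, the graph $\hat Y_e$ is a subtree of spaces in the subgraph of $W_v$ corresponding to a coset of $M^\pm$. So the $\hat Y_e$ and the $C_s$ are uniformly quasi-isometrically embedded in $W_v$, and each ball meets finitely many of them. The boundary $\partial\hat Y_e\subset\partial W_v$ consists of the ends of $Y_e$ and the sets $\partial C_s$ for $s\in Y_e$. We use the inclusions into the $\partial W_v$ to transport boundary points along paths in $T$. If a fixed point of $c\in H_v-1$ lies in $\partial\hat Y_e$, then a power of $c$ fixes $e$.

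As $T'$ is a tree, the two edges of a fork at $v$ determine distinct cosets of $M^\pm$, and the lift of $X_v$ is the only piece meeting both. Applying Lemma \ref{commensurator} to $Q'$, and using quasi-convexity, we obtain:
\begin{itemize}
\item the stabiliser of a fork $\{e,e'\}$ is cyclic, with limit set $\partial\hat Y_e\cap\partial\hat Y_{e'}$,
\item there are finitely many $H$-orbits of forks with non-trivial stabiliser.
\end{itemize}

\begin{lemma}
\label{fixed}
Let $c\in H-1$ be elliptic on $T$, and let $T_c$ be the subtree of points fixed by some non-zero power of $c$. Then the commensurator $Z$ of $\langle c\rangle$ in $H$ is cyclic, $T_c$ contains finitely many forks, and a single non-zero power of $c$ fixes $T_c$.
\end{lemma}

\begin{proof}
The group $Z$ is locally cyclic, so each of its elements fixes a vertex of $T_c$. Its vertex stabilisers embed in $\Gamma$, and so are cyclic. If $T_c$ has no fork at $v$, then $Z_v$ fixes the edges of $T_c$ at $v$. This proves the lemma when there are no forks. Otherwise it shows that each element of $Z$ fixes the centre of a fork. Two forks of $T_c$ in the same $H$-orbit are in the same $Z$-orbit, so there are finitely many $Z$-orbits of forks. Hence $Z$ is finitely generated, and so cyclic. Its orbits in $T_c$ are then finite. Finally, a power of $c$ fixing all the forks fixes $T_c$.
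\end{proof}

Let $q$ be a finite directed path with last edge $e$. Let $\Lambda_q\subset\partial\hat Y_e$ be the closed set of points that can be transported along all of $q$. Let $Y[q]\subset Y_e$ be the subtree formed by the edges that separate two points of $\Lambda_q$. A \emph{branch vertex} of a tree is one of valence at least three.

\begin{lemma}
\label{hulls}
Fix $n\geq1$ and consider the directed paths $q$ of length $n$.
\begin{enumerate}
\item There are finitely many $H$-orbits of pairs $(q,\epsilon)$ with $\epsilon$ an edge of $Y[q]$.
\item If $s\in Y[q]$ and $\Lambda_q$ meets $\partial C_s$, then $s$ has non-trivial stabiliser in $H_q$. In particular, $Y[q]$ has no vertices of valence one.
\item In at most $6m$ of the orbits in (1) does $\epsilon$ meet a branch vertex of $Y[q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A geodesic through $\epsilon$ with ends in $\Lambda_q$ fellow travels a geodesic in the preceding edge space, and so on along $q$. By local finiteness, $(e,\epsilon)$ determines $q$ up to finitely many choices.

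(2) Let $S_q=\{s\mid q\subset L_s\}$. If $s\in S_q$, then $H_q$ contains the stabiliser of $s$ in $\ker\phi$, which is non-trivial. If $s\in Y_e-S_q$, then $q$ and $L_s$ diverge at a fork, so the stabiliser of $s$ in $H_q$ is cyclic. A point of $\Lambda_q\cap\partial C_s$ is then a limit point of the stabiliser of this fork. So it is fixed by a non-trivial element of $H_q$, which must fix $s$.

(3) Collapse the upper edge trees in $X_v$. The result is simply connected, its vertices correspond to the upper edges at $v$, and it has at most one $H_v$-orbit of edges and one of $2$-cells, both free. So Lemma \ref{inertia} applies with $\Sigma$ the set of upper edges, and it shows that $\sum b(H_q,S_q)$, summed over orbits, does not increase with $n$. For $n=1$ the sum is $m$.

Suppose that $Y[q]$ has an edge. Then it contains $S_q$, and we may use it to compute $b(H_q,S_q)$. Infinite cyclic groups have no homology with coefficients in $\D$. So $b(H_q,S_q)$ is at least the number of orbits of edges minus the number of free orbits of vertices. A vertex of valence $d$ in the quotient graph contributes $d/2-1$ to this difference if its group is trivial, and $d/2$ otherwise. Every contribution is non-negative, and that of a branch vertex is at least $d/6$.
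\end{proof}

\section{Corridors}
\label{corridors}

Let $\hat{\mathcal X}$ be the preimage of $\mathcal X$ in $\tilde Q\times\R$. It maps to the complex obtained from $Q'$ by attaching a bigon between $\tau_{j-1}$ and $\tau_j$ for each $j$. So each edge loop in $\hat{\mathcal X}$ determines a conjugacy class in $\ker\pi$, and has a cost. Loops in a vertex space have cost zero.

Let $\gamma$ be a loop of length $n$ in $\Delta_H$. Lift it to $\hat{\mathcal X}$ as follows: place each edge at the level equal to its height, change level along a vertical segment at its endpoint, and continue in $C_s$ to the next edge. In $Q'$, this amounts to reading $\tau$ as $\tau_0$.

Draw the lift as the boundary of a disc. A \emph{matching} is a family of disjoint chords that pairs each crossing of an edge of $T$ with an opposite crossing of the same edge. A chord over $e$ is called a \emph{corridor}. Its endpoints are two vertices of $\hat Y_e$, and its \emph{length} is the number of edges of $Y_e$ that separate them. The complementary \emph{regions} lie over vertices of $T$. Fix a matching of least total length $\LL(\gamma)$. A region is \emph{plain} if it is bounded by two corridors and two arcs interior to vertical segments. The two corridors then have the same endpoints.

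\begin{lemma}
\label{matching}
With constants independent of $\gamma$, the following hold.
\begin{enumerate}
\item The cost of $\gamma$ over $\Gamma$ is $O(\LL(\gamma))$.
\item If $\gamma$ bounds a disc diagram in $\Delta_H$ with $\alpha$ faces, then $\LL(\gamma)=O(\alpha+n)$.
\item The regions that are not plain have $O(n)$ sides in total.
\item Two corridors over $e$ in the boundary of one region never cross an edge of $Y_e$ in opposite directions.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), each corridor is filled by one bigon per edge, and the regions cost nothing. For (2), lift the diagram to $\mathcal X$, thickening each edge to a vertical rectangle of height at most $m$ and each vertex $s$ to a disc in $\{s\}\times\R$. The arcs at half-integer levels form a matching, and they cross each rectangle at most $m$ times. For (3), the regions are the vertices of a tree. At most $n$ of them contain an edge of $\gamma$, and these include all the vertices of valence one and all the non-plain vertices of valence two. If (4) failed, exchanging the endpoints of the two corridors would give a shorter matching.
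\end{proof}

The rest of this section proves the following.

\begin{proposition}
\label{cheap}
Let $\gamma_k$ be finite families of loops in $\Delta_H$, of total length at most $n_k$ and total corridor length $\LL_k$, with $\LL_k/n_k\to\infty$. After passing to a subsequence, $\pi$ extends to a hyperbolic group $\Gamma^*$, containing $\Gamma$ as a quasi-convex subgroup, over which the total cost of $\gamma_k$ is $o(\LL_k)$.
\end{proposition}

\subsection{The limit measure}

For an edge $\epsilon$ of $Y_e$, let $\Omega_e(\epsilon)$ be the set of unordered pairs of vertices or boundary points of $\hat Y_e$ that are separated by $\epsilon$. These sets are compact and open in their union $\Omega_e$.

From now on, corridors and regions include all their $H$-translates, counted with multiplicity. Put mass $1/\LL_k$ on the pair of endpoints of each corridor of $\gamma_k$ that lies over $e$ and has positive length. This gives measures $\nu_{k,e}$ on $\Omega_e$. The numbers $\nu_{k,e}(\Omega_e(\epsilon))$ sum to $1$ over the $m$ orbits of pairs $(e,\epsilon)$. So along a subsequence the measures converge weakly to an $H$-invariant family $\nu=(\nu_e)$ with the same normalisation.

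The measure $\nu_e$ is concentrated on pairs of boundary points. Indeed, only boundedly many edges of $\Delta_H$ lie within a given distance of the point that carries a vertical segment, and each occurs at $m$ levels. So only $O(n_k)$ orbits of edges of corridors lie within a given distance of an endpoint.

An \emph{axis} over $e$ is the pair of fixed points in $\partial\hat Y_e$ of a non-trivial element of $H_e$. A pair in $\partial W_v$ is \emph{special at $v$} if it lies in $\partial\hat Y_e\cap\partial\hat Y_{e'}$ for some fork $\{e,e'\}$ at $v$. Special pairs are axes. A pair in $\Omega_e$ that is not special at an endpoint $v$ of $e$ lies in no $\partial C_s$ with $s\in X_v$. For such an $s$ could not lie in $Y_e$, and so $e$ would form a fork with an edge of $L_s$.

Regard each region over $v$ as a geodesic polygon in $W_v$. Its sides are corridors, single edges, and geodesics between two points of some $C_s$. Choose bands in the non-plain regions equivariantly, by Lemma \ref{bands}, and treat each plain region as a single band.

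\begin{lemma}
\label{balance}
Let $e$ be a lower edge at $v$, and let $F\subset\Omega_e(\epsilon)$ be a compact set of boundary pairs, none of them special at $v$. Let $O$ be a neighbourhood of $F$ in the space of pairs of points of $W_v\cup\partial W_v$. Then there is a smaller neighbourhood $O'$ such that all but $O(n_k)$ of the corridors over $e$ with endpoints in $O'$ are joined, by a band passing near $\epsilon$, to distinct corridors over upper edges with endpoints in $O$. The same holds with upper and lower exchanged. Consequently, away from the pairs special at $v$,
\[
\sum_{e\text{ lower}}\nu_e=\sum_{e\text{ upper}}\nu_e.
\]
\end{lemma}

\begin{proof}
By local finiteness, we may shrink $O$ so that no pair in $\overline O$ lies in the closure of any $C_s$ with $s\in X_v$, or of any other lower edge space. Then $\overline O$ meets finitely many $\Omega_{e'}$, each in a compact set.

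Fix a large number $R$. By Lemmas \ref{bands} and \ref{matching}(3), for all but $O(Rn_k)$ of the corridors in question, either the region over $v$ is plain or the point nearest $\epsilon$ lies at least $R$ deep in a band. If $R$ is large and $O'$ is small, the other side of the band has its endpoints in $O$. So it is a corridor over $e$ or over an upper edge. In the first case it crosses $\epsilon$ in the opposite direction, contrary to Lemma \ref{matching}(4). Bands do not overlap, so distinct corridors have distinct partners.

Letting $k\to\infty$ and then shrinking $O$ gives $\nu_e(F)\leq\sum_{e'\text{ upper}}\nu_{e'}(F)$. A pair that is not special lies over at most one upper and one lower edge, so the equality follows by symmetry.
\end{proof}

\subsection{The support of the limit measure}

\begin{lemma}
\label{axes}
Only finitely many $H$-orbits of axes have positive measure.
\end{lemma}

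\begin{proof}
The axis of $c$ lies over exactly the edges of $T_c$. By Lemma \ref{fixed}, outside the finite subtree spanned by its forks, $T_c$ is a union of directed paths. By Lemma \ref{balance}, the mass of the axis is constant along each of these paths, and is zero if the path ends at a vertex of valence one. An infinite path gives infinitely many $H$-orbits of axes, since the commensurator of $\langle c\rangle$ has finite orbits in $T_c$. So the mass is zero there too. Finally, up to conjugacy and commensurability, only finitely many $\langle c\rangle$ have a fork in $T_c$.
\end{proof}

Call the remaining boundary pairs \emph{leaves}. By Lemma \ref{balance}, almost every leaf can be transported along a unique directed line of $T$, which we call \emph{its line}, and transport preserves the measure. A \emph{past} will mean a directed path with a last edge but no first edge.

\begin{lemma}
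\label{theta}
There is a finite union $\Theta$ of $H$-orbits of pairs $(r,\epsilon)$, where $r$ is a past with last edge $e$ and $\epsilon$ is an edge of $Y_e$, with the following properties. For each $r$, the edges $\epsilon$ with $(r,\epsilon)\in\Theta$ form a subtree. For almost every leaf in $\Omega_e(\epsilon)$, the past $r$ of its line ending with $e$ satisfies $(r,\epsilon)\in\Theta$.
\end{lemma}

\begin{proof}
If $Y[q]$ is a line, then $\Lambda_q$ is an axis by Lemma \ref{hulls}. So we consider only paths $q$ for which $Y[q]$ has a branch vertex. By cocompactness, such a tree is a union of finite \emph{arcs} between consecutive branch vertices.

\emph{The limit trees.} Write $r_j$ for the last $j$ edges of a path or past $r$, and call $(r_j,\epsilon)$ the \emph{$j$-truncation} of $(r,\epsilon)$. For a past $r$ such that every $Y[r_j]$ has a branch vertex, put $Y[r]=\bigcap_jY[r_j]$.

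For a vertex $s$ of $Y[r]$, the stabilisers of $s$ in the groups $H_{r_j}$ are eventually constant. This is clear if $r\subset L_s$. Otherwise they are eventually cyclic, and Lemma \ref{fixed} applies. By Lemma \ref{hulls}(1), the star of $s$ in $Y[r_j]$ is then eventually equal to its star in $Y[r]$. Distinct orbits of pairs $(r,\epsilon)$ have distinct orbits of $j$-truncations for large $j$. So by Lemma \ref{hulls}(3), there are at most $6m$ orbits in which $\epsilon$ meets a branch vertex of $Y[r]$.

Let $\Theta$ consist of the pairs $(r,\epsilon)$ with $\epsilon$ between two branch vertices of $Y[r]$. It is a finite union of orbits. Any other edge of $Y[r]$ lies on a \emph{tail}, meaning a ray whose only branch vertex is its first vertex, unless $Y[r]$ is a line. There are finitely many orbits of tails. No element of $H_r$ translates along a tail, since it would carry branch vertices onto it. Nor does one translate along $Y[r]$ when this is a line, since comparing stars would give $Y[r_j]=Y[r]$ for large $j$. So each tail or line contains infinitely many orbits of edges.

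\emph{Tails persist.} Let $\epsilon_1\epsilon_2\cdots$ be a tail of $Y[r]\subset Y_e$ with end $\xi$, and let $v$ be the upper endpoint of $e$. We claim that, for large $R$, either the leaves crossing $\epsilon_1,\dots,\epsilon_R$ have measure zero, or almost all of them continue over the same upper edge $e'$ and cross the same edge $\epsilon'$ of $Y_{e'}$, where $(re',\epsilon')\notin\Theta$.

The point $\xi$ does not lie over both edges of a fork at $v$. Otherwise it would be fixed by some $c\neq1$ with $r\subset T_c$, and by Lemma \ref{fixed} a power of $c$ would fix $r$ and translate along the tail. So $\xi$ lies over at most one upper edge $e'$, and it is then an end of $Y_{e'}$. By local finiteness, the leaves in question can only continue over $e'$ when $R$ is large. They have one end near $\xi$ and the other in a fixed compact set missing $\xi$. So any given edge far enough along a ray to $\xi$ in $Y_{e'}$ is crossed by all of them once $R$ is large.

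If all these edges gave pairs in $\Theta$, then infinitely many would lie in one $H_{re'}$-orbit. An orbit of $H_r$ would then accumulate at $\xi$ in $W_v$, and so in $\hat Y_e$. This would put branch vertices of $Y[r]$ beyond $\epsilon_1$. The claim follows.

\emph{Weights.} Let $\mu(q,\epsilon)$ be the measure of the leaves crossing $\epsilon$ whose line contains $q$. By Lemma \ref{hulls}(2), it is constant along each arc of $Y[q]$. Let $\Theta_j$ be the set of $j$-truncations of elements of $\Theta$.

Fix $R$ as in the claim for all tails. Take $j$ so large that the stars in $Y[r_j]$ and $Y[r]$ agree along $\Theta$ and along the first $R$ edges of each tail, and that none of the pairs $(re',\epsilon')$ from the claim truncates into $\Theta_j$. By K\"onig's lemma, the following holds for all large $n$: if $|q|=n$ and $\epsilon$ meets a branch vertex of $Y[q]$, then $(q,\epsilon)$ has the same $j$-truncation as some $(r,\epsilon)$ for which that vertex is a branch vertex of $Y[r]$.

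For such $n$, let $\mu_n$ be the largest weight of a pair $(q,\epsilon)$ with $|q|=n$ that does not truncate into $\Theta_j$, or zero if there is none. Follow the arc containing such an $\epsilon$ from one end, up to the first edge that does not truncate into $\Theta_j$. By the choice of $j$ and $n$, this is the first edge of a tail of some $Y[r]$ with $r_j=q_j$, and the arc follows this tail for $R$ edges. The claim now shows that $\mu(q,\epsilon)$ is zero or at most $\mu(qe',\epsilon')$. Hence $\mu_n\leq\mu_{n+1}$.

If some $\mu_n$ were positive, K\"onig's lemma would give an edge $\epsilon$ of some $Y[r]$, with $(r,\epsilon)\notin\Theta$, crossed by a set of leaves of positive measure with past $r$. These leaves would cross the whole tail or line containing $\epsilon$. That consists of infinitely many orbits of edges, contradicting the normalisation of $\nu$. So $\mu_n=0$. As $j$ can be arbitrarily large, the lemma follows.
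\end{proof}

Call two distinct vertices $s,s'$ of $\Delta_H$ \emph{twins} if both are fixed by an element $c\in H$ with $\phi(c)\neq0$. Then $L_s=L_{s'}$, as $c$ translates along both lines.

\begin{proposition}
\label{support}
There are finitely many $H$-orbits of twins $s,s'$ such that almost every leaf joins $\partial C_s$ to $\partial C_{s'}$ for one of them.
\end{proposition}

\begin{proof}
Apply Lemma \ref{theta}, and also its mirror image for futures. We find that, outside a null set of leaves, there are finitely many orbits of triples $(L,e,\epsilon)$ such that a leaf with line $L$ crosses the edge $\epsilon$ of $Y_e$. So it suffices to treat one line $L$. Its stabiliser $P$ acts cocompactly on it, so $P=K\rtimes\Z$, where $K$ fixes $L$ pointwise. For each $e\subset L$, almost all leaves with line $L$ run in a subtree $Y_L\subset Y_e$ on which $K$ acts cocompactly.

Let $S=\{s\mid L_s=L\}$. These vertices have non-trivial stabilisers in $K$, and all other vertices of $Y_L$ have cyclic stabilisers. Blowing up those other vertices with infinite stabiliser to lines gives a $K$-tree as in Section \ref{autos}, and $P$ permutes its non-trivial vertex stabilisers $K_s$, for $s\in S$.

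Let $\Lambda\subset\partial\hat Y_e$ consist of the ends of $Y_L$, the sets $\partial C_s$ for $s\in S$, and the fixed points of the other non-trivial vertex stabilisers. Equivalently, $\Lambda$ is the union of the limit set of $K$ and the sets $\partial C_s$ for $s\in S$. So it is preserved by transport along $L$ and by $P$. It contains the ends of our leaves, by the proof of Lemma \ref{hulls}(2) and by Lemma \ref{fixed}. Collapsing each $\partial C_s$ with $s\in S$ gives a continuous $P$-equivariant map $\Lambda\to\partial K$. Push forward the measure on the leaves with line $L$.

We claim that the result is a current. By compactness, it suffices to show that each pair in $\Lambda$ with distinct images lies in $\Omega_e$ for some $e\subset L$, as it then has a neighbourhood of finite measure. A pair for which this fails is the axis of some $c\in K$, and $L$ is covered by lines $L_s\subset T_c$ with $s\notin S$. As $T_c$ has finitely many forks, one of these lines $L_s$ contains a ray of $L$. For a suitable $g\in P-K$, the vertices $g^is$ with $i\geq0$ then lie in a single $Y_e$, and they have non-trivial stabilisers in $K$. Two of them lie in the same $K$-orbit. So an element of $P-K$ fixes $s$, and $L_s=L$, a contradiction.

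As $P<G$ does not contain $\Z^2$, Proposition \ref{currents} completes the proof.
\end{proof}

\subsection{Refilling the diagrams}

\begin{proof}[Proof of Proposition \ref{cheap}]
We use only the finitely many orbits of axes and twins given by Lemma \ref{axes} and Proposition \ref{support}. Each provides pairs of elements of $\Gamma$ with the same non-trivial image in $G$, as follows.
\begin{itemize}
\item For an axis over $e$, take one period of an invariant path in $\hat Y_e$, and read it in $Q'$ at each of the two endpoints of $e$.
\item For twins $s,s'$ fixed by $c$, and for $e\subset L_s$ taken modulo $\langle c\rangle$, let $\beta$ be a path in $\hat Y_e$ from $x\in C_s$ to $x'\in C_{s'}$. Let $\alpha$ join $x$ to $cx$ in $C_s$, and let $\alpha'$ join $x'$ to $cx'$ in $C_{s'}$. Take the loops $\alpha$ and $\beta\alpha'\beta^{-1}$ in $Q'$.
\end{itemize}
Let $\Gamma^*$ be given by Lemma \ref{attach} for these pairs. Over $\Gamma^*$, two kinds of rectangle have boundaries of uniformly bounded cost. The first is a part of a corridor that runs along one of our axes. The second is a stack of the paths $[s,s']\subset Y_e$, for twins $s,s'$, over any number of consecutive edges $e$ of $L_s$, with its sides in $C_s\times\R$ and $C_{s'}\times\R$. We show that few rectangles cover almost all edges of corridors. All counts are modulo $H$.

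Fix a constant $R_0$ larger than the distance that any of our axes, or any of our paths $[s,s']$, travels in a single intermediate $C_t$. An \emph{occurrence} is a subpath $[s,s']$ of a corridor, between twins, such that the corridor travels further than $R_0$ in both $C_s$ and $C_{s'}$. Distinct occurrences share no edges. The condition for an occurrence defines a compact open neighbourhood of $\partial C_s\times\partial C_{s'}$ in $\Omega_e$, whose measure is concentrated on the leaves in $\partial C_s\times\partial C_{s'}$.

Exhaust these leaves in measure by compact sets and apply Lemma \ref{balance}. We see that all but $o(\LL_k)$ occurrences are joined on both sides, by bands, to occurrences for the same twins over the adjacent edges of $L_s$. Connect two joined occurrences across their region by two arcs, mapped to $C_s$ and $C_{s'}$. Bands are unlinked and joined occurrences are a bounded distance apart, so these arcs can be drawn disjointly if $R_0$ is large enough. The occurrences are now arranged in $o(\LL_k)$ disjoint stacks.

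Next, fix a large number $R$. By weak convergence, all but $o(\LL_k)$ of the remaining edges of corridors lie in subpaths of length at least $R$ along our axes. Distinct such axes share boundedly many edges. So, after trimming, $O(\LL_k/R)$ disjoint rectangles of the first kind cover all but $O(\LL_k/R)+o(\LL_k)$ of the remaining edges.

The discs bounded by $\gamma_k$ have now been cut into rectangles of bounded cost, single edges of corridors, and parts of regions, which cost nothing. So the total cost is $O(\LL_k/R)+o(\LL_k)$. As $R$ was arbitrary, it is $o(\LL_k)$.
\end{proof}

\section{One-relator products}

We can now complete the induction begun in Section \ref{setup}.

\begin{proof}[Proof of Theorem \ref{extension}]
Let $A$ be a factor. It is a free factor of $M^+$, and so is quasi-convex in $\Gamma$. Suppose that $G$ is not hyperbolic or that $A$ is distorted in $G$. Then there are words $u_k$ of length $n_k$ and geodesic words $a_k$ of $A$, equal in $G$, such that
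\[
(|a_k|+\alpha_k)/n_k\to\infty,\qquad\text{where }\alpha_k=\area_G(u_ka_k^{-1}).
\]
The word $u_ka_k^{-1}$ gives a loop of length $O(n_k)$ in $\Delta$, which bounds a van Kampen diagram with at most $\alpha_k$ faces. Each disc component of this diagram lies in one translate of $\Delta_H$. Translating their boundaries into $\Delta_H$, we obtain a family $\gamma_k$ of total length $O(n_k)$. In $\pi_1(Q_0\cup\tau)$, the element $u_ka_k^{-1}$ is a product of conjugates of these loops.

Let $\LL_k$ be their total corridor length. By Lemma \ref{matching}(1), and Lemma \ref{area} for $\Gamma$, we have $\LL_k/n_k\to\infty$. By Proposition \ref{cheap}, and Lemma \ref{area} for $\Gamma^*$, we have $\alpha_k=o(\LL_k)$ along a subsequence. But $\LL_k=O(\alpha_k+n_k)$ by Lemma \ref{matching}(2), a contradiction.
\end{proof}

\begin{theorem}
\label{main}
A one-relator product $G$ of locally indicable groups $A$ and $B$ is hyperbolic if and only if $A$ and $B$ are hyperbolic and $G$ has no Baumslag--Solitar subgroups. In that case $A$ and $B$ are quasi-convex in $G$.
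\end{theorem}

\begin{proof}
Suppose first that the relator $w$ is not a proper power. Then $G$ is the fundamental group of a one-relator extension with factors $A$ and $B$, so Theorem \ref{extension} gives sufficiency and quasi-convexity.

Conversely, let $G$ be hyperbolic. It has no Baumslag--Solitar subgroups. By \eqref{chain}, the module $\Z[G/A]\oplus\Z[G/B]$ has type $\mathrm{FP}_\infty$, and so do $A$ and $B$. Attach finitely many orbits of $2$-cells to their Cayley graphs so as to kill first homology. Replacing the vertices of $\Delta$ by these complexes gives a free cocompact $G$-complex with trivial first homology. It satisfies a linear homological isoperimetric inequality, as $G$ is hyperbolic. Since the map $p$ in \eqref{chain} is injective, a $2$-chain whose boundary lies in one vertex complex uses no $2$-cells of $\Delta$. So $A$ and $B$ also satisfy linear homological isoperimetric inequalities. Groups of type $\mathrm{FP}_2$ with this property are hyperbolic \cite{Ger,KK}.

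Now let $w=r^k$, where $k\geq2$ and $r$ is not a proper power. We use an argument of Duncan and Howie \cite{DH}. Let $\Delta$ be the complex associated with $r$, and order its $2$-cells by a left order of the locally indicable group $(A*B)/\normal{r}$. Each edge lies in finitely many $2$-cells, and in at least two. By transitivity, each $2$-cell has an edge at which it is the greatest of these, and another at which it is the least.

A reduced relative disc diagram for $w$ maps to $\Delta$, each face wrapping $k$ times around a $2$-cell. By Theorem \ref{howie}, adjacent faces have different images. Mark an interior side of a face with $+$ if the face is greater than its neighbour, and a boundary side with $+$ if the face is greatest at that edge. Mark all other sides with $-$. Give a corner the angle $0$ if the mark changes there, and $\pi$ otherwise. Each face has at least $2k$ zero angles. At an interior vertex, the greatest and least faces each contribute $\pi$. By the Gauss--Bonnet formula, the perimeter is at least $2(k-1)$ times the number of faces. So $G$ is hyperbolic relative to $\{A,B\}$. By \cite{Osi}, it is hyperbolic exactly when $A$ and $B$ are, and they are then quasi-convex.
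\end{proof}

\begin{corollary}
\label{iterated}
Let $G_0$ be a locally indicable hyperbolic group. For $1\leq i\leq n$, let $G_i$ be a one-relator product of $G_{i-1}$ with a locally indicable hyperbolic group, whose relator is not a proper power. If $G_n$ has no Baumslag--Solitar subgroups, then it is hyperbolic and every $G_i$ is quasi-convex in it.
\end{corollary}

\begin{proof}
By Theorem \ref{howie}, each $G_i$ is locally indicable and embeds in $G_n$. Apply Theorem \ref{main} at each step.
\end{proof}

\end{document}
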